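\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\G{\mathbb{G}_m}
\def\g{\mathfrak{g}}
\def\U{\mathbf{U}}
\def\B{\mathbf{B}}
\def\tB{\widetilde{\mathbf{B}}}
\def\R{\mathcal{R}}
\def\LL{\mathcal{L}}
\def\K{\mathcal{K}}
\def\q{\mathbf{q}}
\def\ch{\mathrm{ch}\,}
\def\Tor{\mathrm{Tor}}
\def\Res{\mathrm{Res}}
\def\Disc{\mathrm{Disc}\,}
\def\qed{$\hfill \blacksquare$}

\newtheorem*{theo}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\begin{document}
\title{A Lusztig character formula for\\ Kac-Moody quantum groups at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{0.1 Introduction.} When $\g$ is a finite-dimensional simple Lie algebra and $\zeta$ is a root of unity, Lusztig's formula expresses the simple characters of $\U_\zeta(\g)$ through values at $1$ of Kazhdan-Lusztig polynomials (see \cite{KL}, \cite{KT}). For $\g=\mathfrak{sl}_k$, Varagnolo-Vasserot \cite{VV} and Schiffmann \cite{Sc} deduce it from the canonical basis of the Fock space, that is, from a family characterized by an involution and a degree condition. The question makes sense for every symmetrizable Kac-Moody algebra. In that generality the Shapovalov determinants are known (see \cite{KuL}), but we know of no published character formula.

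In this paper we give such a formula, for every symmetrizable $\g$ and every integral highest weight $\lambda$. In particular there is no condition on the level when $\g$ is affine. The ring $\Z[v,v^{-1}]$ is replaced by a ring $\R$ spanned by Frobenius eigenvalues, and the evaluation at $1$ by the map $\varepsilon$ which counts them. We define elements $P(\beta),P_\lambda(\beta)\in\R$ by an involution and a bound on weights, and we show that the simple module $L(\lambda)$ of the small quantum group satisfies
$$\ch L(\lambda)=\frac{\sum_\beta(-1)^{|\beta|}\,\varepsilon(P_\lambda(\beta))\,e^{\lambda-\beta}}{\sum_\beta(-1)^{|\beta|}\,\varepsilon(P(\beta))\,e^{-\beta}}$$
(Theorem 3.1). The corresponding $q$-analogues of the decomposition numbers are positive (Proposition 3.2). We also obtain a formula without recursion: $\dim L(\lambda)_{\lambda-\beta}$ is the number of zeros on the critical line of the $L$-function of one explicit Selberg character sum (Theorem 3.3). The simple integrable modules of the quantum group with divided powers are covered as soon as the order of $\zeta$ is large compared with the entries of the Cartan matrix (Corollary 3.1).

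These formulas are arithmetic. They do not provide a recursion inside a Hecke algebra, and we do not claim that they are an efficient means of computation. On the other hand, the $P_\lambda(\beta)$ are not polynomials in $q^{1/2}$ in general. For the star with nine leaves and $\zeta=\sqrt{-1}$, one of them contains the Ramanujan function $\tau$, and the defining relations of $L(\lambda)$ in the corresponding weight are counted by cusp forms (Theorem 4.1).

Our proofs rely on the description of quantum groups by sheaves on configuration spaces, due to Schechtman-Varchenko \cite{SV}, Bezrukavnikov-Finkelberg-Schechtman \cite{BFS} and Kapranov-Schechtman \cite{KS}. The elements $P(\beta)$ and their recursion come from the theory of multiple Dirichlet series. They are due to Diaconu and Pasol \cite{DP} for the star, where the link with modular forms first appeared, and to Sawin \cite{Sa} in general. Sawin and Whitehead \cite{SW} relate them to the cohomology of Nichols algebras. What we add is the application to simple characters, with and without divided powers, and the results of Sections 3.2 and 3.3. Finally, we note that Belkale and Fakhruddin \cite{BF} have recently related the weights of KZ motives to quantum groups.

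\paragraph{0.2 Notations.} Let $\g$ be a symmetrizable Kac-Moody algebra with linearly independent simple roots $\alpha_i$ and coroots $h_i$, where $i$ runs over a finite ordered set $I$. Let $X$ be a weight lattice containing fundamental weights $\Lambda_i$. Put $a_{ij}=\langle h_i,\alpha_j\rangle$, choose $d_i\in\N^*$ such that $(d_ia_{ij})$ is symmetric, and set $(\lambda,\alpha_i)=d_i\langle h_i,\lambda\rangle$. For $\beta=\sum_i\beta_i\alpha_i$ in $Q^+=\bigoplus_i\N\alpha_i$ put $|\beta|=\sum_i\beta_i$.

Let $\zeta\in\C$ be a root of unity and $\zeta_i=\zeta^{d_i}$. Let $N$ and $N_i$ be the orders of $\zeta^2$ and $\zeta_i^2$. We assume that $N_i>1$ for all $i$.

Let $q$ be a power of a prime $p$, congruent to $1$ modulo $4$ and modulo $2N$. Fix characters $\chi$ and $\varphi$ of $\F_q^*$ of orders $N$ and $2$, and a nontrivial additive character $\psi$. Thus $\chi(-1)=\varphi(-1)=1$. These characters are extended to $\F_{q^m}$ by the norm and the trace. Sheaves have coefficients in $\overline{\mathbb{Q}}_\ell$, $\ell\neq p$, which we identify with $\C$.

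\section{Simple modules and Nichols algebras.}

\paragraph{1.1} For $\lambda\in X$, let $L(\lambda)$ be the simple module of highest weight $\lambda$ of the small quantum group. It is the unique $X$-graded space with operators $E_i,F_i$ of degrees $\pm\alpha_i$ such that
\begin{enumerate}
\item[i)] $[E_i,F_j]=\delta_{ij}(\zeta^{(\mu,\alpha_i)}-\zeta^{-(\mu,\alpha_i)})/(\zeta_i-\zeta_i^{-1})$ in weight $\mu$,
\item[ii)] it is generated under the $F_i$ by a nonzero vector $v_\lambda$ of weight $\lambda$, and $\bigcap_i\mathrm{Ker}\;E_i=\C v_\lambda$.
\end{enumerate}

\paragraph{1.2} Fix $\lambda$. Following Rosso \cite{R}, we add a vertex $\infty$ to $I$ and set $(\alpha_\infty,\alpha_i)=-(\lambda,\alpha_i)$, $(\alpha_\infty,\alpha_\infty)=d_\infty=0$. Put $\widetilde{Q}^+=Q^+\oplus\N\alpha_\infty$. Let $\tB$ be the Nichols algebra with generators $x_i$, $i\in I\cup\{\infty\}$, and braiding $\zeta^{(\alpha_i,\alpha_j)}$. This is the subalgebra of the quantum shuffle algebra generated by the letters. The operators $\partial_i$, $\partial'_i$ which delete an initial (resp. final) letter $i$, and kill the other words, satisfy
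$$\partial_i(uu')=\partial_i(u)u'+\zeta^{(\alpha_i,\deg u)}u\,\partial_i(u'),\qquad
\partial'_i(uu')=u\,\partial'_i(u')+\zeta^{(\alpha_i,\deg u')}\partial'_i(u)u'.$$
Let $\B$ and $\tB_1$ be the parts of $\tB$ of degree $0$ and $1$ in $x_\infty$. The algebra $\B$ is the negative half of the small quantum group. We give $x_i$ the weight $-\alpha_i$ for $i\in I$, and $x_\infty$ the weight $\lambda$. The Verma module $M(\lambda)$ has character $e^\lambda\,\ch\B$.

\begin{lem} The operators $F_i$ define an action of $\B$ on $L(\lambda)$, and the component of degree $\beta+\alpha_\infty$ of $\Tor^{\tB}_{j+1}(\C,\C)$ is isomorphic to $\Tor^{\B}_j(\C,L(\lambda))_{\lambda-\beta}$.
\end{lem}
\noindent\textit{Proof.} For $u\in\tB_1$ of weight $\mu$ and $i\in I$ set $F_iu=x_iu-\zeta^{-(\mu,\alpha_i)}ux_i$. Let $L'$ be the span of the vectors $F_{i_1}\cdots F_{i_k}x_\infty$. Clearly $\tB_1=L'\B$. By induction on $k$ we have $\partial'_iL'=0$ for $i\in I$, so that $\partial'_i(ub)=u\,\partial'_i(b)$ for $u\in L'$, $b\in\B$. Any nonzero homogeneous element of $\B$ is sent to a nonzero scalar by some product of the $\partial'_i$. Hence the multiplication $L'\otimes\B\to\tB_1$ is bijective.

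A direct computation gives, for $i,j\in I$,
$$\partial_iF_ju=\zeta^{(\alpha_i,\alpha_j)}F_j\partial_iu+\delta_{ij}(1-\zeta^{-2(\mu,\alpha_i)})u.$$
Thus the operators $E_iu=\zeta_i^2(\zeta_i-\zeta_i^{-1})^{-1}\zeta^{(\mu,\alpha_i)}\partial_iu$ preserve $L'$ and satisfy 1.1 i). If $u\in L'$ is killed by all the $E_i$, then every word occurring in $u$ begins and ends with the letter $\infty$. As this letter occurs only once, $u\in\C x_\infty$. Therefore $L'\simeq L(\lambda)$.

The bimodule $\tB_1$ is free as a right $\B$-module, and $x_i$ acts on $\tB_1\otimes_\B\C=L'$ by $F_i$. The part of degree $1$ in $x_\infty$ of the bar complex of $\tB$ is the two-sided bar complex of this bimodule, shifted by one. It computes $\C\otimes^L_\B\tB_1\otimes^L_\B\C=\C\otimes^L_\B L'$. \qed

\paragraph{1.3} Let $\U_\zeta(\g)$ be Lusztig's quantum group with divided powers and, for $\lambda$ dominant, let $V(\lambda)$ be its simple module of highest weight $\lambda$. Let $\g^*$ be the Kac-Moody algebra with simple roots $N_i\alpha_i$ and coroots $h_i^*=h_i/N_i$ (see \cite{L}, 2.2.4). Write $\lambda=\lambda_0+\lambda_1$ with $0\leq\langle h_i,\lambda_0\rangle<N_i$ and $\langle h_i^*,\lambda_1\rangle\in\N$. Let $V^*(\lambda_1)$ be the simple $\g^*$-module of highest weight $\lambda_1$. Its character is given by the Weyl-Kac formula. We need Lusztig's tensor product theorem in the following generality.

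\begin{prop} If $N_i>-a_{ij}$ for all $i\neq j$, then $\ch V(\lambda)=\ch L(\lambda_0)\cdot\ch V^*(\lambda_1)$.
\end{prop}
\noindent\textit{Proof.} By \cite{L}, Corollary 7.1.7, the product $F_i^{(N_i)}F_j$ is a linear combination of the elements $F_i^{(s)}F_jF_i^{(N_i-s)}$ with $0\leq s\leq-a_{ij}$. Those with $s>0$ are polynomials in $F_i,F_j$. Since $F_i^{(N_i)}$ kills the highest weight vector $v_0$ of $V(\lambda_0)$, the subspace generated from $v_0$ by the $F_j$ is stable under all divided powers, hence is equal to $V(\lambda_0)$. Using the contravariant form we get $\bigcap_i\mathrm{Ker}\;E_i=\C v_0$. Thus $V(\lambda_0)=L(\lambda_0)$.

Call an $X$-graded space \textit{admissible} if it is a weight module for each rank one subalgebra of $\U_\zeta(\g)$ and if $E_i^{(a)}$ commutes with $F_j^{(b)}$ for $i\neq j$. The coproduct makes a tensor product of admissible spaces admissible. These relations suffice to compute the contravariant form on monomials. Hence an admissible space which is generated by a highest weight vector, and has no other singular line, is determined by its highest weight.

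The numbers $\eta_i=\zeta_i^{N_i^2}$ and $\eta_{ij}=\zeta^{N_iN_j(\alpha_i,\alpha_j)}$ are signs. Let $\sigma_i$ act on the weight space $\lambda_1-\sum_jn_jN_j\alpha_j$ of $V^*(\lambda_1)$ by $\prod_{j<i}\eta_{ij}^{n_j}$. If $e_i,f_i$ are the Chevalley generators of $\g^*$, set
$$E_i=F_i=0,\qquad E_i^{(N_i)}=e_i\,\eta_i^{h_i^*-1}\sigma_i,\qquad F_i^{(N_i)}=f_i\,\sigma_i.$$
For fixed $i$ this is the pullback by the rank one Frobenius map (\cite{L}, 35.1.9). For $i\neq j$, commuting $E_i^{(N_i)}$ with $F_j^{(N_j)}$ produces the sign $\eta_{ij}$ twice. So $V^*(\lambda_1)$ is admissible.

Consider $V(\lambda_0)\otimes V^*(\lambda_1)$. On each subspace $V(\lambda_0)\otimes w$, with $w$ a weight vector, $E_i$ and $F_i$ act through the first factor up to nonzero scalars. On $v_0\otimes V^*(\lambda_1)$, the operators $E_i^{(N_i)}$ and $F_i^{(N_i)}$ act through the second factor up to nonzero scalars. Hence the tensor product is generated by its highest weight vector and has no other singular line. It is therefore isomorphic to $V(\lambda)$. \qed

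\section{Kazhdan-Lusztig polynomials with Frobenius eigenvalues.}

\paragraph{2.1} We say that $\omega\in\C^*$ has weight $w\in\Z$ if $|\omega|=q^{w/2}$. Let $\R$ be the integral group ring of the group of all such numbers. It is graded by the weight. We identify $P=\sum_\omega n_\omega[\omega]$ with the function $P\{m\}=\sum_\omega n_\omega\omega^m$ of $m\in\N^*$. Set
$$\q=[q],\qquad\varepsilon(P)=\sum_\omega n_\omega,\qquad\overline{P}=\sum_\omega n_\omega[\,\omega/|\omega|^2\,].$$
The ring involution $P\mapsto\overline{P}$ changes the sign of the weights. We call $P$ \textit{effective} if $n_\omega\geq0$ for all $\omega$. A sum over the points of an $\F_q$-variety stands for the function whose value at $m$ is the sum over its $\F_{q^m}$-points.

\paragraph{2.2} For $\beta\in\widetilde{Q}^+$, let $X_\beta\simeq\A^{|\beta|}$ be the space of families $f=(f_i)$ of monic polynomials in $t$, with $\deg f_i=\beta_i$. If $\pi$ is a monic polynomial we write $\pi^\beta=(\pi^{\beta_i})$. On the open set where $\prod_if_i$ is squarefree, let $\LL_\beta$ be the Kummer sheaf with trace function
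\begin{equation}\label{E:kummer}
\prod_i(\varphi\chi^{d_i})(\Disc f_i)\prod_{i<j}\chi(\Res(f_i,f_j))^{(\alpha_i,\alpha_j)}.
\end{equation}
Let $\K_\beta$ be its intersection complex on $X_\beta$, normalized so that $\K_\beta[|\beta|]$ is perverse. Let $a(f)$ be the trace function of $\K_\beta$. Let $H^i_\beta$ be the $i$th cohomology group of its stalk at the point $t^\beta$, and set
$$P(\beta)=\sum_i(-1)^i[H^i_\beta]\in\R,$$
where $[H]$ is the sum of the Frobenius eigenvalues on $H$. We have $P(\beta)=1$ for $|\beta|\leq1$.The complex $\K_\beta$ is invariant under translations of $t$. It is also equivariant for a power of the action of $\G$ which dilates the roots and contracts $X_\beta$ to $t^\beta$. By the contraction principle \cite{Sp}, the stalk and the costalk at $t^\beta$ are $R\Gamma(X_\beta,\K_\beta)$ and $R\Gamma_c(X_\beta,\K_\beta)$. Since $\K_\beta$ is pure, $H^i_\beta$ has weights $\leq i$ as a stalk and weights $\geq i$ as a cohomology group (see \cite{BBD}). Thus
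\begin{equation}\label{E:pure}
H^i_\beta\ \text{is pure of weight}\ i.
\end{equation}

\paragraph{2.3} The following characterization is Sawin's \cite{Sa}. We give the proof in our normalization.

\begin{prop} The following properties hold and, with the initial values above, they determine $P$ and $a$ by induction on $|\beta|$.
\begin{enumerate}
\item[i)] If $\prod_if_i$ and $\prod_ig_i$ are coprime, then
$$a(fg)=a(f)\,a(g)\prod_{i,j}\chi(\Res(f_i,g_j))^{(\alpha_i,\alpha_j)}.$$
\item[ii)] If $\pi$ is irreducible of degree $k$ over $\F_{q^m}$, then
$$a(\pi^\beta)=\chi(\Disc\pi)^{(\beta,\beta)/2}\,\varphi(\Disc\pi)^{|\beta|}\,P(\beta)\{km\}.$$
\item[iii)] If $|\beta|\geq2$, then $P(\beta)$ has weights $\leq|\beta|-2$ and
$$\q^{|\beta|}\,\overline{P(\beta)}=\sum_{f\in X_\beta}a(f).$$
\end{enumerate}
\end{prop}
\noindent\textit{Proof.} The product map $X_\beta\times X_\gamma\to X_{\beta+\gamma}$ is \'etale on the set of coprime pairs. There, the pullback of $\LL_{\beta+\gamma}$ is $\LL_\beta\boxtimes\LL_\gamma$ tensored with the lisse Kummer sheaf displayed in i). The same then holds for the intersection complexes, which proves i).

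For ii), let $c$ be a root of $\pi$. The norm map from the Weil restriction of $X_\beta$ along $\F_{q^{km}}/\F_{q^m}$ to $X_{k\beta}$ is \'etale at $(t-c)^\beta$. The functions $\Disc f_i$ and $\Res(f_i,f_j)$ pull back to their own norms, multiplied by units whose values at this point are $\pm(\Disc\pi)^{\beta_i^2}$ and $\pm(\Disc\pi)^{\beta_i\beta_j}$. So $\K_{k\beta}$ pulls back to the tensor induction of $\K_\beta$, twisted by a lisse sheaf of rank one. Taking traces gives ii).

Put $d=|\beta|\geq2$. The complex $\K_\beta$ is constant along the curve of points $(t-c)^\beta$. Hence the support condition gives $H^i_\beta=0$ for $i>d-2$, and (\ref{E:pure}) gives the bound on weights. Let $P'(\beta)$ be the element attached to $\chi^{-1}$, and let ${}^\vee$ denote the inversion of eigenvalues. By the trace formula, the contraction principle and Verdier duality,
$$\q^dP'(\beta)^\vee=\sum_fa(f)=\q P(\beta)+T,$$
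where $T$ is the sum over the points not of the form $(t-c)^\beta$. By i) and ii), $T$ is determined by the $P(\gamma)$ with $|\gamma|<d$. The left-hand side has weights $\geq d+2$, while $\q P(\beta)$ has weights $\leq d$. Therefore $-\q P(\beta)$ is the part of $T$ of weights $\leq d$. This shows by induction that $P'(\beta)$ is the complex conjugate of $P(\beta)$, which gives iii). It also proves the uniqueness. \qed

\paragraph{2.4} For $\beta\in Q^+$ set $P_\lambda(\beta)=P(\beta+\alpha_\infty)$. Let $X^\circ_\beta\subset X_\beta$ be the open set defined by $\prod_if_i(0)\neq0$. For $\mu\in X$ and $f\in X^\circ_\beta$ put
$$a_\mu(f)=a(f)\prod_i\chi(f_i(0))^{-(\mu,\alpha_i)},\qquad R_\mu(\beta)=\sum_{f\in X^\circ_\beta}a_\mu(f)\in\R.$$
Let $\K_{\lambda,\beta}$ be the restriction of $\K_{\beta+\alpha_\infty}$ to the slice $\{f_\infty=t\}\simeq X_\beta$. By translation invariance it is the intersection complex of a Kummer sheaf $\LL_{\lambda,\beta}$ on the open set $U_\beta$ where $t\prod_if_i$ is squarefree. By Proposition 2.3 i), its trace at $t^\gamma g$, for $g\in X^\circ_{\beta-\gamma}$, is
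\begin{equation}\label{E:trace}
P_\lambda(\gamma)\,a_{\lambda-\gamma}(g).
\end{equation}
Dividing Proposition 2.3 iii) by $\q$, we see that the $P_\lambda(\beta)$ are characterized by the Kazhdan-Lusztig conditions
\begin{gather*}
P_\lambda(0)=1,\qquad P_\lambda(\beta)\ \text{has weights}<|\beta|\ \text{if}\ \beta\neq0,\\
\q^{|\beta|}\,\overline{P_\lambda(\beta)}=\sum_{0\leq\gamma\leq\beta}P_\lambda(\gamma)\,R_{\lambda-\gamma}(\beta-\gamma).
\end{gather*}

\paragraph{2.5} We now recall the theorem of Kapranov and Schechtman (\cite{KS}, Section 3.3), in the case of a diagonal braiding $(q_{ij})$. Consider on the squarefree locus of $X_\beta(\C)$ the rank one local system with the following monodromy. A half turn of two roots of $f_i$ acts by $-q_{ii}$, and a full turn of a root of $f_i$ around a root of $f_j$, $j\neq i$, acts by $q_{ij}q_{ji}$. Normalize its intersection complex as in 2.2. Then the cohomology in degree $|\beta|-j$ of the stalk at $t^\beta$ is the component of degree $\beta$ of $\Tor_j(\C,\C)$ over the Nichols algebra of $(q_{ij})$.

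To apply this over $\F_q$ we need the following lemma, which is proved in Section 5.1.

\begin{lem} The dimension of $H^i_\beta$ does not change if $\overline{\F}_q$ is replaced by $\C$.
\end{lem}

The complex local system attached to (\ref{E:kummer}) is the one just described for $q_{ij}=\zeta^{(\alpha_i,\alpha_j)}$, up to replacing $\zeta$ by a Galois conjugate. This does not affect dimensions. Hence
\begin{equation}\label{E:tor}
\dim H_\beta^{|\beta|-j}=\dim\Tor_j^{\tB}(\C,\C)_\beta,\qquad\forall\;\beta\in\widetilde{Q}^+.
\end{equation}

\section{The character formula.}

\paragraph{3.1} We can now state the main result.

\begin{theo} Let $\lambda\in X$ and $\beta\in Q^+$.
\begin{enumerate}
\item[i)] The component of weight $i$ of $(-1)^iP_\lambda(\beta)$ is effective. Its image under $\varepsilon$ is $\dim\Tor^\B_{|\beta|-i}(\C,L(\lambda))_{\lambda-\beta}$, and in particular does not depend on $q$.
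\item[ii)] We have $(\ch\B)^{-1}=\sum_\beta(-1)^{|\beta|}\varepsilon(P(\beta))\,e^{-\beta}$ and
$$\ch L(\lambda)=\sum_{\beta\in Q^+}(-1)^{|\beta|}\,\varepsilon(P_\lambda(\beta))\;\ch M(\lambda-\beta).$$
\end{enumerate}
\end{theo}
\noindent\textit{Proof.} By (\ref{E:pure}), the component in i) is $[H^i_{\beta+\alpha_\infty}]$. Its dimension is given by (\ref{E:tor}) and Lemma 1.1. If $M$ is a finitely generated graded $\B$-module, a minimal free resolution of $M$ is finite in each weight, so that
$$\ch M=\ch\B\cdot\sum_j(-1)^j\,\ch\Tor_j^\B(\C,M).$$
Statement ii) follows by taking $M=\C$ and using (\ref{E:tor}), then $M=L(\lambda)$ and using i). \qed

\paragraph{}Together with Proposition 1.3 this gives
\begin{cor} Assume that $N_i>-a_{ij}$ for all $i\neq j$. For every dominant weight $\lambda=\lambda_0+\lambda_1$,
$$\ch V(\lambda)=\ch V^*(\lambda_1)\cdot\frac{\sum_\beta(-1)^{|\beta|}\,\varepsilon(P_{\lambda_0}(\beta))\,e^{\lambda_0-\beta}}{\sum_\beta(-1)^{|\beta|}\,\varepsilon(P(\beta))\,e^{-\beta}}.$$
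\end{cor}

\paragraph{3.2} Define $D_\lambda(\beta)\in\R$ by inverting the unitriangular matrix of the $P_\lambda(\beta)$:
\begin{equation}\label{E:inv}
\sum_{0\leq\gamma\leq\beta}(-1)^{|\gamma|}D_\lambda(\gamma)\,P_{\lambda-\gamma}(\beta-\gamma)=\delta_{\beta,0}.
\end{equation}
By induction, $D_\lambda(\beta)$ has weights $<|\beta|$ for $\beta\neq0$.

\begin{prop} The element $D_\lambda(\beta)$ is effective, and $\varepsilon(D_\lambda(\beta))=[M(\lambda):L(\lambda-\beta)]$.
\end{prop}
\noindent\textit{Proof.} The second statement follows from Theorem 3.1 ii). Let $j:X^\circ_\beta\to X_\beta$ be the inclusion. It is affine, so $\mathcal{M}=j_!j^*\K_{\lambda,\beta}[|\beta|]$ is perverse. Let $\mathcal{I}_\gamma$ be the simple perverse sheaf $\K_{\lambda-\gamma,\beta-\gamma}[|\beta-\gamma|]$, placed on the closed subset $t^\gamma X_{\beta-\gamma}$ of $X_\beta$. By (\ref{E:trace}) and (\ref{E:inv}), the classes $[\mathcal{M}]$ and $\sum_\gamma D_\lambda(\gamma)[\mathcal{I}_\gamma]$ have the same trace function over every $\F_{q^m}$. By the Chebotarev theorem they are equal in the Grothendieck group. Thus $D_\lambda(\beta)$ is the class of the sum of the composition factors of $\mathcal{M}$ supported at $t^\beta$. \qed

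\paragraph{3.3} We now remove the recursion. For $f\in X_\beta$ let $s(f)$ be the sum of all the roots of $\prod_if_i$. Consider the Selberg character sum
$$S_{\lambda,\beta}=\sum_{f\in U_\beta}\psi(s(f))\prod_i(\varphi\chi^{d_i})(\Disc f_i)\;\chi(f_i(0))^{-(\lambda,\alpha_i)}\prod_{i<j}\chi(\Res(f_i,f_j))^{(\alpha_i,\alpha_j)}.$$
For $\g=\mathfrak{sl}_2$, sums of this kind were evaluated by Anderson \cite{A} and Evans \cite{E}.

\begin{theo} Let $d=|\beta|$ and assume that $p>d$. Then
$$S_{\lambda,\beta}\{m\}=(-1)^d(\omega_1^m+\cdots+\omega_r^m),\qquad r=\frac{d!}{\prod_i\beta_i!},\qquad 0<|\omega_k|\leq q^{d/2},$$
and
$$\dim L(\lambda)_{\lambda-\beta}=\#\{k\;|\;|\omega_k|=q^{d/2}\}.$$
\end{theo}
\noindent In particular the weight multiplicity is determined by the first $r$ values of $S_{\lambda,\beta}$.

\medskip
\noindent\textit{Proof.} We may assume that $d>0$. Let $\K^!$ be the extension by zero of $\LL_{\lambda,\beta}$ to $X_\beta$. Let $\LL_\psi$ be the Artin-Schreier sheaf, and set $\Phi(\K)=R\Gamma_c(X_\beta,\K\otimes s^*\LL_\psi)$. The following lemma is proved in Section 5.2.

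\begin{lem} For $\K=\K^!$ and for $\K=\K_{\lambda,\beta}$, the natural map $\Phi(\K)\to R\Gamma(X_\beta,\K\otimes s^*\LL_\psi)$ is an isomorphism.
\end{lem}

Consider the exact sequence of perverse sheaves
$$0\to\mathcal{N}\to\K^![d]\to\K_{\lambda,\beta}[d]\to0.$$
Lemma 3.1 holds for $\mathcal{N}$ as well. Since $X_\beta$ is affine, Artin's vanishing theorem shows that $\Phi$ sends the three terms to complexes concentrated in degree $0$. By Lemma 3.1 and \cite{BBD}, the space $\Phi(\K_{\lambda,\beta}[d])$ is pure of weight $d$. The sheaf $\K^![d]$ has weights $\leq d$. Its quotient of weight $d$ is geometrically semisimple and has no quotient supported outside $U_\beta$, hence is equal to $\K_{\lambda,\beta}[d]$. So $\mathcal{N}$ and $\Phi(\mathcal{N})$ have weights $<d$. By the trace formula the $\omega_k$ are the eigenvalues on $\Phi(\K^![d])$. It remains to compute two Euler characteristics.

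Let $\K$ be $\K^!$ or $\K_{\lambda,\beta}$, and write $\mathrm{eu}$ for the Euler characteristic with compact supports. By equivariance under dilations, the cohomology sheaves of $Rs_!\K$ are lisse and tame on $\G$. Hence
$$\mathrm{eu}\,\Phi(\K)=\mathrm{eu}(s^{-1}(0),\K)-\mathrm{eu}(s^{-1}(1),\K).$$
Stratify $X_\beta$ by the type of the factorization $f=t^\gamma\prod_{b=1}^k(t-c_b)^{\gamma_b}$, where the $c_b$ are distinct and nonzero and the $\gamma_b$ are nonzero. A stratum is the quotient of the space $C_k$ of such $k$-tuples $(c_b)$ by the group of permutations preserving $(\gamma_b)$. By the proof of Proposition 2.3 i), the cohomology sheaves of $\K$ pull back to sums of Kummer sheaves on $C_k$. As $p>d$, all coverings involved have degree prime to $p$, so Euler characteristics are multiplicative (see \cite{I1}).

The space $C_k$ is the complement of a hyperplane arrangement in $\A^k$ whose M\"obius function takes the value $(-1)^kk!$ at the origin. The linear form $s=\sum_b|\gamma_b|c_b$ does not vanish on any nonzero flat, again because $p>d$. By inclusion-exclusion,
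$$\mathrm{eu}(C_k\cap s^{-1}(0))-\mathrm{eu}(C_k\cap s^{-1}(1))=(-1)^kk!.$$
For $\K^!$ only the open stratum contributes, and $\mathrm{eu}\,\Phi(\K^!)=(-1)^dr$. For $\K_{\lambda,\beta}$ we obtain a sum over ordered decompositions,
$$\mathrm{eu}\,\Phi(\K_{\lambda,\beta})=\sum_{k\geq0}\;\sum_{\gamma+\gamma_1+\cdots+\gamma_k=\beta}(-1)^k\,\varepsilon(P_\lambda(\gamma))\prod_{b=1}^k\varepsilon(P(\gamma_b)).$$
By Theorem 3.1 ii) this is $(-1)^d\dim L(\lambda)_{\lambda-\beta}$. \qed

\section{Cusp forms in indefinite type.}

\paragraph{4.1} Let $n\geq2$ be even. In this section the Dynkin diagram of $\g$ is the star with center $0$ and leaves $1,\ldots,n-1$, and $d_i=1$ for all $i$. We take $\zeta=\sqrt{-1}$, so that $\chi=\varphi$, and $q=p\equiv1\;(\mathrm{mod}\;4)$. Set
$$\lambda=\Lambda_0,\qquad\beta=3\alpha_0+\alpha_1+\cdots+\alpha_{n-1}.$$
By Proposition 1.3, $L(\lambda)=V(\lambda)$. Let $S_k$ be the space of cusp forms of weight $k$ for $SL_2(\Z)$. Let $\mathbf{s}_k\in\R$ be the sum of the roots of $\det(x^2-T_px+p^{k-1}\,|\,S_k)$. By Deligne's theorem it is homogeneous of weight $k-1$. Put $c_j=\binom{n}{j}-\binom{n}{j-1}$.

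\begin{theo} We have
$$P_\lambda(\beta)\in\Z[\q]-\sum_{0\leq j<n/2}c_j\,\q^j\,\mathbf{s}_{n+2-2j}.$$
The number of relations of weight $\lambda-\beta$ in a minimal presentation of the $\B$-module $L(\lambda)$ is $2\sum_jc_j\dim S_{n+2-2j}$.
\end{theo}
\noindent\textit{Proof.} The vertex $\infty$ behaves as an $n$th leaf. Let $P_{k,l}$ be the value of $P$ on the sum of $k\alpha_0$ and of $l$ distinct leaves, so that $P_\lambda(\beta)=P_{3,n}$. A point of the corresponding space consists of a monic polynomial $f$ of degree $k$ and of points $y_1,\ldots,y_l$ of the line, and (\ref{E:kummer}) becomes $\prod_j\varphi(f(y_j))$. Hence $P_{k,0}=P_{0,l}=1$. Moreover $P_{1,l}=0$ for $l>0$, since the local system then has nontrivial monodromy around each branch of a divisor with normal crossings.

We apply Proposition 2.3. If $f$ is quadratic and squarefree, then $\sum_y\varphi(f(y))=-1$, with the convention $\varphi(0)=0$. Adding the contribution of the squares gives
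$$\q^{l+2}\,\overline{P_{2,l}}=(-1)^l(\q^2-\q)+\q\sum_{j=0}^l\binom{l}{j}(\q-1)^{l-j}P_{2,j}.$$
By induction, $P_{2,l}\in\Z[\q]$.

Now let $f$ be cubic. If $f=(t-u)^3$, then $\sum_{y\neq u}\varphi(f(y))=0$, and only the point $y_1=\cdots=y_n=u$ contributes. If $f=(t-u)^2(t-v)$ with $u\neq v$, then each $y_j$ equal to $u$ contributes the factor $\varphi(u-v)$, while $\sum_{y\neq u}\varphi(f(y))=-\varphi(u-v)$. As $n$ is even,
\begin{equation}\label{E:cubic}
\q^{n+3}\,\overline{P_{3,n}}-\q P_{3,n}=\q(\q-1)\sum_{j=0}^n(-1)^j\binom{n}{j}P_{2,j}+\sum_{f\;\text{squarefree}}\Big(\sum_y\varphi(f(y))\Big)^n.
\end{equation}
The last sum is $\q(\q-1)$ times the sum over all elliptic curves $E$, weighted by $|\mathrm{Aut}\,E|^{-1}$, of the trace of Frobenius on
$$H^1(E)^{\otimes n}=\bigoplus_{j=0}^{n/2}\big(\mathrm{Sym}^{n-2j}H^1(E)\big)(-j)^{\oplus c_j}.$$
By the Eichler-Shimura-Deligne theorem \cite{D}, the weighted sum of the traces on $\mathrm{Sym}^kH^1(E)$ is $-1-\mathbf{s}_{k+2}$ for even $k>0$, and it is $\q$ for $k=0$.

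Put $C=\sum_{j<n/2}c_j\q^j\mathbf{s}_{n+2-2j}$. The right-hand side of (\ref{E:cubic}) thus belongs to $\q\Z[\q]+\q C-\q^2C$. The element $C$ is homogeneous of weight $n+1$, and $-\q P_{3,n}$ is the part of (\ref{E:cubic}) of weights $\leq n+3$. This proves the first statement. Since $n+1=|\beta|-1$ is odd, the component of $P_\lambda(\beta)$ of this weight is exactly $-C$. Theorem 3.1 i) now gives $\dim\Tor_1^\B(\C,L(\lambda))_{\lambda-\beta}=\varepsilon(C)$. \qed

\paragraph{4.2} The first cusp form occurs for $n=10$. In that case there are exactly two relations of weight $\lambda-\beta$, and
$$P_\lambda(\beta)\{1\}=A(p)-\tau(p),$$
where $A\in\Z[x]$ is independent of $p$ and $\tau$ is the Ramanujan function. By (\ref{E:inv}), the component of weight $11$ of the decomposition number $D_\lambda(\beta)$ is $\mathbf{s}_{12}$.

\section{Appendix.}

In both proofs we put $d=|\beta|$ and use the finite map $\nu:Y=\A^d\to X_\beta$ which forgets the order of the roots $y_1,\ldots,y_d$. Over the squarefree locus it is a Galois covering with group $\mathfrak{S}_\beta=\prod_i\mathfrak{S}_{\beta_i}$. The extension by zero and the intersection complex of a local system $\LL$ are therefore the $\mathfrak{S}_\beta$-invariants in the direct images of the corresponding extensions of $\nu^*\LL$. So we may work on $Y$.

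\paragraph{5.1} \textit{Proof of Lemma 2.1.} The sheaf $\LL=\nu^*\LL_\beta$ is a product of Kummer sheaves in the functions $y_a-y_b$. It is defined over the strict henselization $O$ of $\Z[e^{i\pi/N}]$ at a prime above $p$. Let $j$ be the inclusion of the complement of the diagonals in $Y_O$. Blowing up the partial diagonals in order of increasing dimension turns their union into a divisor with relative normal crossings, along which $\LL$ is tame. Hence $j_!\LL$ and $Rj_*\LL$ are locally acyclic over $O$, and their formation commutes with base change.

The functors of nearby and vanishing cycles are exact for the perverse $t$-structure (\cite{I2}, Section 4). The intersection complex $\K$ is the perverse image of $j_!\LL\to Rj_*\LL$. It is thus locally acyclic, and it restricts to the intersection complex on both fibers.

Let $u$ be the inclusion of the complement of the zero section, and blow up this section. On the chart with coordinates $y_1,y_2/y_1,\ldots,y_d/y_1$, the extension by zero of $u^*\K$ is the external product of a Kummer sheaf in $y_1$, extended by zero, with a locally acyclic complex. The same holds on the other charts. By proper direct image, $u_!u^*\K$ is locally acyclic. So is the cone of $u_!u^*\K\to\K$, which means that $\K$ has constant cohomology along the zero section. It remains to take $\mathfrak{S}_\beta$-invariants. \qed

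\paragraph{5.2} \textit{Proof of Lemma 3.1.} We now write $\K$ for the extension by zero or the intersection complex of $\LL=\nu^*\LL_{\lambda,\beta}$ on $Y$. Set
$$\overline{Y}=\{([y_0:\cdots:y_d],z)\in\mathbb{P}^d\times\A^1\;|\;y_1+\cdots+y_d=zy_0\}.$$
The graph of $s$ is an open immersion $j:Y\to\overline{Y}$, and the projection $\overline{s}:\overline{Y}\to\A^1$ is proper. The cone $\mathcal{C}$ of $j_!\K\to Rj_*\K$ is supported on $\{y_0=0\}$. We claim that it is locally acyclic over $\A^1$.

Fix a point $([0:b_1:\cdots:b_d],z_0)$ of $\overline{Y}$. Choose a nonzero value $c$ among the $b_a$, and put $J=\{a\;|\;b_a=c\}$. As $p>d$, we may add $zy_0/|J|$ to the coordinates $y_a$ with $a\in J$. This identifies $\overline{s}^{-1}(0)\times\A^1$ with $\overline{Y}$. In an affine chart, $\LL$ is a product of Kummer sheaves in the linear forms $y_0$, $y_a$ and $y_a-y_{a'}$, on the complement of their zeros. Those forms which vanish at the given point are not changed by the translation, and the others are units. So, \'etale locally at this point, $\LL$ and its domain of definition are pulled back from $\overline{s}^{-1}(0)$. The same then holds for $\K$ and $\mathcal{C}$, and the claim follows.

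The cohomology sheaves of $R\overline{s}_*\mathcal{C}$ are therefore lisse on $\A^1$. They are equivariant for a power of the dilations, hence geometrically constant. Thus $R\Gamma_c(\A^1,R\overline{s}_*\mathcal{C}\otimes\LL_\psi)=0$, and
$$R\Gamma_c(\A^1,Rs_!\K\otimes\LL_\psi)\simeq R\Gamma_c(\A^1,Rs_*\K\otimes\LL_\psi)\simeq R\Gamma(\A^1,Rs_*\K\otimes\LL_\psi).$$
The last isomorphism holds because $Rs_*\K$ is tame at infinity, so that its product with $\LL_\psi$ is totally wild there. \qed

\small
\begin{thebibliography}{BBD}
\bibitem[A]{A} G. Anderson, \textit{The evaluation of Selberg character sums}, C. R. Acad. Sci. Paris 311 (1990).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \textit{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BF]{BF} P. Belkale, N. Fakhruddin, \textit{Weights of KZ motives and quantum groups}, arXiv:2610.26774.
\bibitem[BFS]{BFS} R. Bezrukavnikov, M. Finkelberg, V. Schechtman, \textit{Factorizable sheaves and quantum groups}, Lecture Notes in Math. 1691 (1998).
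\bibitem[D]{D} P. Deligne, \textit{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'em. Bourbaki 355 (1969).
\bibitem[DP]{DP} A. Diaconu, V. Pasol, \textit{Moduli of hyperelliptic curves and multiple Dirichlet series}, preprint (2018).
\bibitem[E]{E} R. Evans, \textit{The evaluation of Selberg character sums}, Enseign. Math. 37 (1991).
\bibitem[I1]{I1} L. Illusie, \textit{Th\'eorie de Brauer et caract\'eristique d'Euler-Poincar\'e}, Ast\'erisque 82--83 (1981).
\bibitem[I2]{I2} L. Illusie, \textit{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).
\bibitem[KS]{KS} M. Kapranov, V. Schechtman, \textit{Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. 16 (2020).
\bibitem[KT]{KT} M. Kashiwara, T. Tanisaki, \textit{Kazhdan-Lusztig conjecture for affine Lie algebras with negative level}, Duke Math. J. 77 (1995).
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \textit{Tensor structures arising from affine Lie algebras I--IV}, J. Amer. Math. Soc. 6--7 (1993--94).
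\bibitem[KuL]{KuL} S. Kumar, G. Letzter, \textit{Shapovalov determinant for restricted and quantized restricted enveloping algebras}, Pacific J. Math. 179 (1997).
\bibitem[L]{L} G. Lusztig, \textit{Introduction to quantum groups}, Birkh\"auser (1993).
\bibitem[R]{R} M. Rosso, \textit{Quantum groups and quantum shuffles}, Invent. Math. 133 (1998).
\bibitem[Sa]{Sa} W. Sawin, \textit{General multiple Dirichlet series from perverse sheaves}, J. Number Theory 262 (2024).
\bibitem[SW]{SW} W. Sawin, I. Whitehead, \textit{Functional equations of axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra}, arXiv:2507.08662.
\bibitem[SV]{SV} V. Schechtman, A. Varchenko, \textit{Quantum groups and homology of local systems}, in Algebraic geometry and analytic geometry (Tokyo, 1990), Springer (1991).
\bibitem[Sc]{Sc} O. Schiffmann, \textit{The Hall algebra of a cyclic quiver and canonical bases of Fock spaces}, Internat. Math. Res. Notices (2000).
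\bibitem[Sp]{Sp} T. A. Springer, \textit{A purity result for fixed point varieties in flag manifolds}, J. Fac. Sci. Univ. Tokyo 31 (1984).
\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, \textit{On the decomposition matrices of the quantized Schur algebra}, Duke Math. J. 100 (1999).
\end{thebibliography}
\end{document}
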